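\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sp}{Sp}

\title[Density Theorems for Fock Spaces]{Density Theorems for Fock Spaces in Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the density theorems for Fock spaces of one variable fail in $\C^n$ only exceptionally. For almost every lattice, and for all weights whose complex Hessian is comparable to the identity, sampling and interpolation are characterized by density with respect to the Monge--Amp\`ere measure. In particular, in every dimension the Gaussian generates a Gabor frame over almost every lattice of covolume less than one. For an arbitrary separated sequence, the same density conditions characterize sampling and interpolation up to arbitrarily small perturbations.
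\end{abstract}

\maketitle

\section{Introduction}

Boundedness, compactness and Schatten class membership of a Toeplitz operator with positive symbol on a Fock space can be read off from the masses that the symbol gives to small balls. This is classical for the Gaussian weight \cite{Zhu}, and Oliver and Pascuas \cite{OP} proved it for all weights on $\C$ with doubling Laplacian. Invertibility lies deeper. For a sum of point masses it is already the sampling problem, whose solution is known only in one variable. We study that problem in $\C^n$, in the following setting.

Let $dV$ be Lebesgue measure and let $H_v=(\partial^2v/\partial z_j\partial\bar z_k)$ denote the complex Hessian of $v$. A \emph{weight} is a real function $\phi\in C^2(\C^n)$ such that $mI\le H_\phi\le MI$ for some $m,M>0$. The Fock space $F^2_\phi$ consists of the entire functions with
$$
\|f\|_\phi^2:=\int_{\C^n}|f|^2e^{-2\phi}\,dV<\infty .
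$$
The Toeplitz operator with symbol $\mu\ge0$ is defined by $\langle T_\mu f,f\rangle_\phi=\int|f|^2e^{-2\phi}d\mu$. Let $\Lambda$ be a \emph{separated} sequence, meaning that the mutual distances of its points are bounded below, and let $\mu_\Lambda=\sum_{\lambda\in\Lambda}\delta_\lambda$. Then $\Lambda$ is \emph{sampling} if $T_{\mu_\Lambda}$ is invertible, that is, if $\sum|f(\lambda)|^2e^{-2\phi(\lambda)}\simeq\|f\|_\phi^2$. It is \emph{interpolating} if every sequence with $\sum|c_\lambda|^2e^{-2\phi(\lambda)}<\infty$ is the restriction of some $f\in F^2_\phi$. Put
$$
\M(H):=(2/\pi)^n\det H,\qquad d\nu_\phi:=\M(H_\phi)\,dV,
$$
and define the lower and upper densities
$$
D^-_\phi(\Lambda):=\liminf_{R\to\infty}\inf_{z}\frac{\mu_\Lambda(B(z,R))}{\nu_\phi(B(z,R))},\qquad
D^+_\phi(\Lambda):=\limsup_{R\to\infty}\sup_{z}\frac{\mu_\Lambda(B(z,R))}{\nu_\phi(B(z,R))}.
$$
The classical Fock space $F^2$ corresponds to $\phi=\frac\pi2|z|^2$, for which $d\nu_\phi=dV$.

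When $n=1$, a separated sequence is sampling if and only if $D^-_\phi>1$, and interpolating if and only if $D^+_\phi<1$. This is due to Lyubarskii, Seip and Wallst\'en \cite{Ly,Se,SW} in the classical case, and to Berndtsson, Ortega-Cerd\`a and Seip \cite{BO,OS} for general weights. Marco, Massaneda and Ortega-Cerd\`a \cite{MMO} extended it to doubling weights. For $n\ge2$ the density conditions are still necessary, by the work of Lindholm \cite{Li} and of Gr\"ochenig, Haimi, Ortega-Cerd\`a and Romero \cite{GHOR}. The latter paper also constructs some sampling sequences of almost critical density. But the conditions are no longer sufficient. For instance, $2\Z[i]\times t\Z[i]$ is not sampling for $F^2$, however small $t$ is.

It has been unclear whether such examples are the rule or the exception, even for lattices in the classical space, where sampling means that the Gaussian generates a Gabor frame. Special families of lattices are treated in \cite{Gr11,PR,GL}. The best general result known to us is due to Luef and Wang \cite{LW}: almost every lattice of covolume less than $n!/n^n$ is sampling. Necessity only requires covolume less than $1$, so the gap is exponential in $n$.

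We close this gap and prove that density is generically the only obstruction. Almost every lattice of covolume less than $1$ is sampling for $F^2$ (Theorem~\ref{thm:classical}). More strongly, for almost every lattice the one-variable theorem holds as stated above, for all weights simultaneously (Theorem~\ref{thm:weighted}). Finally, an arbitrary separated sequence satisfies $D^-_\phi>1$, respectively $D^+_\phi<1$, if and only if it has arbitrarily small perturbations that are sampling, respectively interpolating (Theorem~\ref{thm:perturb}). We do not describe the exceptional lattices explicitly.

The proofs rest on two observations. Gram determinants of reproducing kernels have plurisubharmonic logarithms, so a lower bound at one configuration spreads to most configurations of a holomorphic family. And a very weak bound of this kind becomes a uniform estimate after an arbitrarily small change of weight. Several ingredients have predecessors. Counting eigenvalues of Toeplitz operators is Landau's method \cite{La}. Determinants and small changes of weight are used for Fekete points in \cite{LO,GHOR}. Lemma~\ref{lem:entropy} is a concrete form of the subharmonicity of the Fuglede--Kadison determinant \cite{Br}. Passing from products to general polarized abelian varieties by semicontinuity is the method of Ito \cite{It}, and Entov and Verbitsky \cite{EV} applied homogeneous dynamics to an analogous packing problem for tori. The viscosity argument in Section~\ref{sec:weighted} follows \cite{EGZ}.

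Section~\ref{sec:basic} collects the estimates we need and computes traces of Toeplitz operators. Lattices are treated in Section~\ref{sec:classical} for the classical space and in Section~\ref{sec:weighted} for general weights. Section~\ref{sec:perturb}, which is independent of those two, deals with arbitrary sequences.

The notation $A\lesssim B$ stands for $A\le CB$ with $C$ independent of the relevant variables, and $A\simeq B$ for a two-sided bound. The volume of a set $E$ is $|E|$, and psh means plurisubharmonic.

\section{Basic Properties}\label{sec:basic}

Unless otherwise indicated, constants in this section depend only on $n$, $m$ and $M$. The following standard fact comes from the Poincar\'e lemma, uniform estimates for $\db$ in a ball and interior estimates for the Laplacian (see \cite{Li,SV}).

\begin{lemma}\label{lem:potential}
Let $v\in C^2(B(a,2r))$ be real with $\|H_v\|\le A$. Then there is a holomorphic function $h$ on $B(a,r)$ such that
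$|v-\re h|+r|\nabla(v-\re h)|\le C_nAr^2$ there.
\end{lemma}

The Bochner--Martinelli formula, applied to $ue^{-h}$, then gives for every $C^1$ function $u$
\begin{equation}\label{eq:submean}
|u(z)|^2e^{-2\phi(z)}\lesssim\int_{B(z,1)}|u|^2e^{-2\phi}dV+\sup_{B(z,1)}|\db u|^2e^{-2\phi}.
\end{equation}
In particular $T_{\mu_\Lambda}$ is bounded if $\Lambda$ is separated. By H\"ormander's theorem \cite{Ho1}, for a $\db$-closed $(0,1)$-form $\alpha$ the equation $\db u=\alpha$ has a solution with $\|u\|_\phi\lesssim\|\alpha\|_\phi$. The reproducing kernels $K_z$ of $F^2_\phi$ satisfy, for some $c>0$,
\begin{equation}\label{eq:kernel}
\|K_z\|_\phi\simeq e^{\phi(z)},\qquad |K_z(w)|\lesssim e^{\phi(z)+\phi(w)-c|z-w|}
\end{equation}
(see \cite{De,Li,SV}). We put $k_z=K_z/\|K_z\|_\phi$ and
$$
\Gr_\phi(z_1,\dots,z_N):=\det\big(\langle k_{z_i},k_{z_j}\rangle_\phi\big)=\|k_{z_1}\wedge\dots\wedge k_{z_N}\|^2\in[0,1].
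$$
This is the product of the squared distances from each $k_{z_j}$ to the span of its predecessors. We shall use repeatedly that $\log\|F\|$ is psh, or identically $-\infty$, when $F$ is a holomorphic or antiholomorphic map into a Hilbert space.

Fix a smooth radial probability density $\chi$ supported in $B(0,1/2)$, let $\chi_r=r^{-2n}\chi(\cdot/r)$, and put $\phi_r=\phi*\chi_r$. This is a weight with the same $m$ and $M$, and
$$
0\le\phi_r-\phi\lesssim r^2,\qquad|\nabla H_{\phi_r}|\lesssim1/r.
$$
So $F^2_{\phi_r}=F^2_\phi$ with equivalent norms. Let $q_a$ be the Hermitian form with Hessian $H_{\phi_r}(a)$ and let $\varrho=r^{1/4}$. Lemma~\ref{lem:potential} provides a holomorphic $h_a$ with $h_a(a)=\phi_r(a)$ and
\begin{equation}\label{eq:model}
|\phi_r(z)-q_a(z-a)-\re h_a(z)|\lesssim r^{-1/4}\qquad(z\in B(a,\varrho)).
\end{equation}
For $r$ large, $\theta$ will denote a smooth function with values in $[0,1]$ and $|\nabla\theta|\le1$, supported in $B(0,\varrho)$ and equal to $1$ on $B(0,\varrho/2)$.

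For a bounded set $E$, let $T_E$ be the Toeplitz operator with symbol $\mathbf 1_E\,dV$, and let $\N_t(E)$ be the number of its eigenvalues greater than $t$.

\begin{proposition}\label{prop:trace}
Let $E$ be a ball of radius $R$ or a cube of side $R$. Then $\tr T_E=\int_E\|K_z\|_\phi^2e^{-2\phi}dV$ and $\N_{1/2}(E)$ are both equal to $\nu_\phi(E)+o(R^{2n})$ as $R\to\infty$, uniformly in the position of $E$.
\end{proposition}

\begin{proof}
By \eqref{eq:kernel},
$$
\tr(T_E-T_E^2)=\int_E\int_{\C^n\setminus E}|K_z(w)|^2e^{-2\phi(z)-2\phi(w)}dV(w)\,dV(z)\lesssim R^{2n-1}.
$$
The eigenvalues lie in $[0,1]$, so $\N_t(E)=\tr T_E+O_t(R^{2n-1})$ for $0<t<1$. By the min-max principle, replacing $\phi$ by $\phi_r$ changes each eigenvalue by a factor bounded above and below in terms of $r$. Hence it changes $\tr T_E$ by $O_r(R^{2n-1})$.

It also changes $\nu_\phi(E)$ by $O_r(R^{2n-1})$. Indeed, let $\zeta$ be a cutoff with bounded second derivatives, equal to $1$ on $E$ and to $0$ at distance greater than $1$ from $E$. Then
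$$
\int\zeta\big((dd^c\phi)^n-(dd^c\phi_r)^n\big)=\sum_{j=0}^{n-1}\int(\phi-\phi_r)\,dd^c\zeta\wedge(dd^c\phi)^j\wedge(dd^c\phi_r)^{n-1-j}.
$$

It remains to show that, for the weight $\phi_r$, the function $\|K_a\|^2e^{-2\phi_r(a)}$ equals $\M(H_{\phi_r}(a))+o(1)$ as $r\to\infty$, uniformly in $a$. Note that $\int e^{-2q_a}dV=1/\M(H_{\phi_r}(a))$. The upper bound follows from \eqref{eq:model} and the mean value inequality
$$
|f(a)e^{-h_a(a)}|^2\int_{B(0,\varrho)}e^{-2q_a}dV\le\int_{B(a,\varrho)}|fe^{-h_a}|^2e^{-2q_a(z-a)}dV.
$$
For the lower bound use the entire function $\theta(z-a)e^{h_a}-u$, where $u$ is H\"ormander's correction. By \eqref{eq:model} and \eqref{eq:submean}, both $\|u\|_{\phi_r}$ and $u(a)e^{-\phi_r(a)}$ are $o(1)$.
\end{proof}

The densities in \cite{GHOR} are defined with $\tr T_{B(z,R)}$ in place of $\nu_\phi(B(z,R))$. By Proposition~\ref{prop:trace} they agree with ours, so the main result of that paper reads as follows.

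\begin{theorem}[\cite{GHOR}]\label{thm:necessary}
If $\Lambda$ is sampling for $F^2_\phi$ then $D_\phi^-(\Lambda)>1$. If it is interpolating then $D_\phi^+(\Lambda)<1$.
\end{theorem}

Averaging over the centers of the balls shows that the densities of a separated sequence can also be computed with cubes. They are clearly unchanged by bounded displacements of the points. We end with a local criterion for sampling.

\begin{lemma}\label{lem:local}
Let $\e>0$ and let $\Lambda$ be separated and not sampling. Then for every $R\ge R_0(n,m,M,\e)$ there are $b\in\C^n$ and an entire function $f$ such that
\begin{equation}\label{eq:bad}
|f(b)|=e^{\phi(b)},\quad |f|\le e^{\phi+R+\e|z-b|^2}\ \text{on }\C^n,\quad |f|\le e^{\phi-R^3}\ \text{on }\Lambda\cap B(b,2R).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, for all $f\in F^2_\phi$ and all $b$,
$$
|f(b)|e^{-\phi(b)}\le e^{R^3}\max_{\Lambda\cap B(b,2R)}|f|e^{-\phi}+e^{-R}\sup_{z}|f(z)|e^{-\phi(z)-\e|z-b|^2}.
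$$
By \eqref{eq:submean}, the square of the last supremum is at most $C_\e\int|f|^2e^{-2\phi-\e|z-b|^2}dV$. Squaring and integrating in $b$, we get
$\|f\|_\phi^2\le C_R\sum_\Lambda|f|^2e^{-2\phi}+C'_\e e^{-2R}\|f\|_\phi^2$.
For large $R$ this makes $\Lambda$ sampling.
\end{proof}

\section{Lattices in the Classical Fock Space}\label{sec:classical}

In this section $\phi=\frac\pi2|z|^2$, so that $k_\lambda(z)=e^{\pi\langle z,\lambda\rangle-\pi|\lambda|^2/2}$. A lattice is a set $\Lambda=A\Z^{2n}$ with $A\in GL_{2n}(\R)$, and its covolume is $\vol\Lambda=|\det A|$. The lattices of covolume $v$ form a copy $X_v$ of $SL_{2n}(\R)/SL_{2n}(\Z)$, which carries an invariant probability measure.

Let $\sigma(z,w)=\operatorname{Im}\langle z,w\rangle$ and let $\Sp$ be the group of real linear maps preserving $\sigma$. We call $\Lambda$ \emph{irrational} if no nonzero multiple of $\sigma$ is integer valued on $\Lambda\times\Lambda$. Let $\mathfrak H$ be the Siegel space of symmetric $n\times n$ matrices $\tau=X+iY$ with $Y>0$. On $L^2(\R^n)$ consider the Gaussians and the time-frequency shifts
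$$
g_\tau(t)=e^{\pi i\,\tau t\cdot t},\qquad W_{x+i\xi}\,g(t)=e^{2\pi i\xi\cdot t-\pi ix\cdot\xi}g(t-x).
$$

\begin{theorem}\label{thm:classical}\hspace*{\fill}
\begin{enumerate}[(a)]
\item For every $v<1$ the sampling lattices for $F^2$ form an open subset of full measure of $X_v$. For every $v>1$ so do the interpolating lattices.
\item If $\Lambda$ is irrational and $\vol\Lambda<1$, then $\{W_\lambda g_\tau\}_{\lambda\in\Lambda}$ is a frame of $L^2(\R^n)$ for all $\tau$ outside a closed pluripolar subset of $\mathfrak H$.
\end{enumerate}
\end{theorem}

We first recall some duality theory. The adjoint lattice $\Lambda^\circ=\{\mu:\sigma(\mu,\Lambda)\subset\Z\}$ has covolume $1/\vol\Lambda$. For a Schwartz function $g$, the system $\{W_\lambda g\}_{\lambda\in\Lambda}$ is a frame if and only if $\{W_\lambda g\}_{\lambda\in\Lambda^\circ}$ is a Riesz sequence. This is part of \cite[Theorem 3.1]{Gr07}. For $g=g_{iI}$, after the Bargmann transform, that theorem also gives the following.

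\begin{theorem}[\cite{Gr07}]\label{thm:duality}
For a lattice $\Lambda$ the following are equivalent:
\begin{enumerate}
\item $\Lambda$ is sampling for $F^2$.
\item No nonzero entire function with $|f|\lesssim e^{\pi|z|^2/2}$ vanishes on $\Lambda$.
\item $\Lambda^\circ$ is interpolating for $F^2$.
\item No nonzero bounded sequence satisfies $\sum_{\lambda\in\Lambda^\circ}c_\lambda k_\lambda(z)=0$ for all $z$.
\end{enumerate}
\end{theorem}

These conditions are open in $\Lambda$, as was first shown in \cite{FK}. Indeed, suppose that $\Lambda_j\to\Lambda$, that $f_j$ vanishes on $\Lambda_j$ and that $\sup|f_j|e^{-\phi}=1$. Replacing $f_j$ by $f_j(z+\lambda)e^{-\pi\langle z,\lambda\rangle-\pi|\lambda|^2/2}$ for a suitable $\lambda\in\Lambda_j$, we may assume that $|f_j|e^{-\phi}\ge1/2$ somewhere in a fixed compact set. A limit of the $f_j$ then violates (2).

A lattice is interpolating exactly when its Gram matrix
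$$
G(\lambda,\mu)=\langle k_\mu,k_\lambda\rangle=e^{\pi i\sigma(\lambda,\mu)-\pi|\lambda-\mu|^2/2}
$$
is invertible on $\ell^2(\Lambda)$. Observe that
\begin{equation}\label{eq:twist}
G(\lambda+\gamma,\mu+\gamma)=e^{\pi i\sigma(\lambda,\gamma)}G(\lambda,\mu)e^{-\pi i\sigma(\mu,\gamma)}.
\end{equation}
Fix a basis of $\Lambda$, and let $\Lambda(j)$ be the set of the $N_j=4^{nj}$ lattice points with coordinates in $[0,2^j)$. The set $\Lambda(j+1)$ is a disjoint union of translates of $\Lambda(j)$. By \eqref{eq:twist} and Fischer's determinant inequality, the sequence $N_j^{-1}\log\Gr_\phi(\Lambda(j))$ decreases. We denote its limit by $\mathcal E(\Lambda)\in[-\infty,0]$.

\begin{lemma}\label{lem:improve}
If $\Lambda$ is interpolating then $\mathcal E(\Lambda)>-\infty$. If $\mathcal E(\Lambda)>-\infty$ then $s\Lambda$ is interpolating for every $s>1$.
\end{lemma}

\begin{proof}
The first assertion is clear, since $G\ge cI$. Suppose that $s\Lambda$ is not interpolating. By Theorem~\ref{thm:duality} there is a nonzero bounded sequence with $\sum c_\lambda k_{s\lambda}(z)=0$ for all $z$. Replacing $z$ by $z/s$ gives
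$$
\sum c_\lambda e^{-\pi(s^2-1)|\lambda|^2/2}\,k_\lambda=0 .
$$
Thus the orthogonal projection $\Pi$ of $\ell^2(\Lambda)$ onto $\ker G$ is nonzero. By \eqref{eq:twist}, $G$ commutes with unitary operators that translate the index and multiply by phases, and hence so does $\Pi$. Therefore all diagonal entries of $\Pi$ have the same value $\beta>0$.

Let $G_j$ and $\Pi_j$ be the compressions to $\ell^2(\Lambda(j))$. Since $G\Pi=0$ and the entries of $\Pi$ are bounded by $1$,
$$
\tr(G_j\Pi_j)=-\sum_{\lambda\in\Lambda(j),\ \mu\notin\Lambda(j)}G(\lambda,\mu)\Pi(\mu,\lambda)=o(N_j).
$$
Let $0<t<1$, and let $n_j$ be the number of eigenvalues of $G_j$ in $[0,t]$. From $I\le\mathbf 1_{[0,t]}(G_j)+G_j/t$ and $0\le\Pi_j\le I$ we obtain $\beta N_j=\tr\Pi_j\le n_j+o(N_j)$. As $\tr G_j=N_j$, we have $\log\det G_j\le n_j\log t+N_j$. Hence $\mathcal E(\Lambda)\le\beta\log t+1$, and letting $t\to0$ gives $\mathcal E(\Lambda)=-\infty$.
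\end{proof}

For $\tau=X+iY\in\mathfrak H$ define $S_\tau\in\Sp$ by $S_\tau(x+i\xi)=Y^{1/2}x+iY^{-1/2}(\xi-Xx)$. The map $(U,\tau)\mapsto US_\tau$ is a diffeomorphism of $U(n)\times\mathfrak H$ onto $\Sp$, and unitary maps preserve Gram matrices. The rule $W_\lambda W_\mu=e^{\pi i\sigma(\lambda,\mu)}W_{\lambda+\mu}$ and a Gaussian integral give
\begin{equation}\label{eq:gram}
\langle W_\lambda g_\tau,W_\mu g_\tau\rangle=\|g_\tau\|^2\,G(S_\tau\lambda,S_\tau\mu).
\end{equation}

\begin{lemma}\label{lem:entropy}
Suppose that $S\Lambda$ is interpolating for some $S\in\Sp$. Then there is a pluripolar set $\mathcal P\subset\mathfrak H$ such that $sS_\tau\Lambda$ is interpolating for all $s>1$ and $\tau\notin\mathcal P$.
\end{lemma}

\begin{proof}
By \eqref{eq:gram},
$$
\frac1{N_j}\log\Gr_\phi(S_\tau\Lambda(j))+\log\|g_\tau\|^2=\frac1{N_j}\log\Big\|\bigwedge_{\lambda\in\Lambda(j)}W_\lambda g_\tau\Big\|^2 .
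$$
The right side is psh in $\tau$, because $\tau\mapsto g_\tau\in L^2(\R^n)$ is holomorphic. These functions decrease to $\mathcal E(S_\tau\Lambda)+\log\|g_\tau\|^2$. By the hypothesis and Lemma~\ref{lem:improve}, the limit is finite at some point of the connected space $\mathfrak H$. So it is psh, and the set $\mathcal P$ where it equals $-\infty$ is pluripolar. Lemma~\ref{lem:improve} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
For $v>1$ let $O_v$ be the set of $\Lambda\in X_v$ such that $S\Lambda$ is interpolating for some $S\in\Sp$. It is open and $\Sp$-invariant. It contains $v^{1/2n}\Z[i]^n$, whose Gram matrix is a tensor product of matrices that are invertible by the one-variable theorem.

(a) By Moore's theorem \cite{Mo}, every closed noncompact subgroup of $SL_{2n}(\R)$ acts ergodically on $X_v$. Hence $O_v$ has full measure. Fix $s>1$. By Lemma~\ref{lem:entropy}, for each $\Lambda\in O_v$ the lattice $sS\Lambda$ is interpolating for almost every $S\in\Sp$. By Fubini's theorem there is an $S$ such that $sS\Lambda$ is interpolating for almost every $\Lambda\in X_v$. So almost every lattice of covolume $s^{2n}v$ is interpolating, and $s^{2n}v$ is an arbitrary number greater than $1$. The statement on sampling follows from Theorem~\ref{thm:duality}, since $\Lambda\mapsto\Lambda^\circ$ is a diffeomorphism.

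(b) The $\Sp$-orbit of an irrational lattice is dense in $X_v$ (see also \cite{EV}). Indeed, $\Sp$ is a maximal connected subgroup of $SL_{2n}(\R)$, so by Ratner's theorem \cite{Ra} an orbit is either dense or closed of finite volume. In the second case the stabilizer of the lattice is Zariski dense in $\Sp$, by Borel's density theorem. The alternating forms it preserves are then just the multiples of $\sigma$, and they form a rational subspace. So the lattice is not irrational.

Now write $\Lambda^\circ=s\Lambda'$ with $s>1$ and $v=\vol\Lambda'>1$. The lattice $\Lambda'$ is irrational, so it lies in $O_v$. By Lemma~\ref{lem:entropy}, the closed set of those $\tau$ for which $S_\tau\Lambda^\circ$ is not interpolating is pluripolar. For all other $\tau$, \eqref{eq:gram} shows that $\{W_\lambda g_\tau\}_{\lambda\in\Lambda^\circ}$ is a Riesz sequence, and we conclude by duality.
\end{proof}

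\section{Lattices in Weighted Fock Spaces}\label{sec:weighted}

Here a statement about almost every lattice refers to Lebesgue measure on $GL_{2n}(\R)$. The exceptional set in the next theorem does not depend on the weight.

\begin{theorem}\label{thm:weighted}
Almost every lattice $\Lambda\subset\C^n$ has the following properties for every weight $\phi$.
\begin{enumerate}[(a)]
\item $\Lambda$ is sampling for $F^2_\phi$, that is, $T_{\mu_\Lambda}$ is invertible, if and only if $D^-_\phi(\Lambda)>1$.
\item $\Lambda$ is interpolating for $F^2_\phi$ if and only if $D^+_\phi(\Lambda)<1$.
\end{enumerate}
\end{theorem}

Write $d=1/\vol\Lambda$. We say that $\Lambda$ is \emph{unobstructed} if the following hold for every positive definite Hermitian form $q$:
\begin{enumerate}[(i)]
\item if $\M(H_q)<d$, no nonzero entire function with $|f|\lesssim e^q$ vanishes on $\Lambda$;
\item if $\M(H_q)>d$, then $\Lambda$ is interpolating for $F^2_q$.
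\end{enumerate}

\begin{lemma}\label{lem:unobstructed}
Almost every lattice is unobstructed.
\end{lemma}

\begin{proof}
Write $q=\frac\pi2|Az|^2$ with $A\in GL_n(\C)$. Then $\vol(A\Lambda)=\M(H_q)/d$. By Theorems~\ref{thm:classical} and~\ref{thm:duality}, almost every $\Lambda$ satisfies (i) and (ii) for all $q$ in a fixed countable dense set. The conclusion of (i) passes from $q$ to every smaller form. By Theorem~\ref{thm:duality}, the conclusion of (ii) says that no nonzero sequence with $|c_\lambda|\lesssim e^{-q(\lambda)}$ satisfies $\sum c_\lambda e^{\langle z,\lambda\rangle}\equiv0$. So it passes to every larger form. Since the hypotheses in (i) and (ii) are open conditions on $q$, the lemma follows.
\end{proof}

To reduce general weights to quadratic ones we rescale. Let $R_j\to\infty$ and $b_j\in\C^n$. Take $h_j$ from Lemma~\ref{lem:potential} for $\phi$ on $B(b_j,R_j)$, and define on the unit ball
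$$
\phi^j(z)=R_j^{-2}(\phi-\re h_j)(b_j+R_jz).
$$
After passing to a subsequence, $\phi^j$ converges uniformly to a function $\phi^\infty$ whose distributional Hessian satisfies $mI\le H_{\phi^\infty}\le MI$. The Monge--Amp\`ere operator is weakly continuous under uniform convergence \cite{BT}. Applied to mollifications of $\phi^\infty$, this shows that $\nu_{\phi^\infty}=\M(H_{\phi^\infty})\,dV$. Applied to $\phi^j$, it shows that $\nu_{\phi^\infty}(B)=\lim R_j^{-2n}\nu_\phi(b_j+R_jB)$ for every ball $B$ relatively compact in the unit ball. Therefore
\begin{equation}\label{eq:blowdown}
d/D^+_\phi(\Lambda)\le\M(H_{\phi^\infty})\le d/D^-_\phi(\Lambda)\quad\text{almost everywhere.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $\Lambda$ be unobstructed. By Theorem~\ref{thm:necessary}, only sufficiency is in question.

\smallskip
\noindent(a) Suppose that $D^-_\phi(\Lambda)>1$ but $\Lambda$ is not sampling. Choose $\e>0$ with $(1+2\e/m)^n<D^-_\phi(\Lambda)$. Take $R_j\to\infty$, and $f_j$, $b_j$ satisfying \eqref{eq:bad} with $R=R_j$. The psh functions
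$$
u_j(z)=R_j^{-2}(\log|f_j|-\re h_j)(b_j+R_jz)
$$
satisfy $u_j\le\phi^j+\e|z|^2+1/R_j$ and $u_j(0)=\phi^j(0)$. By the compactness theorem for psh functions and Hartogs' lemma \cite[Section 3.2]{Ho2}, a subsequence converges in $L^1_{\rm loc}$ to a psh function $u$ with
$$
u\le\phi^\infty+\e|z|^2,\qquad u(0)=\phi^\infty(0).
$$

\emph{Claim: if $p$ is a real quadratic polynomial and $u-p$ has a local maximum at $z_0$, then $H_p\ge0$ and $\M(H_p)\ge d$.}

The first inequality holds because $u$ is psh. Suppose that $\M(H_p)<d$. Adding a small multiple of $|z-z_0|^2$ to $p$, we may assume in addition that $H_p>0$ and that the maximum is strict on a small closed ball centered at $z_0$. Let $z_j$ maximize $u_j-p$ on that ball. The $L^1$ convergence gives $\liminf(u_j-p)(z_j)\ge(u-p)(z_0)$, and then Hartogs' lemma gives $z_j\to z_0$.

Let $q$ be the Hermitian form with $H_q=H_p$, and put $w_j=b_j+R_jz_j$. The function $R_j^2p(z_j+w/R_j)-q(w)$ is pluriharmonic in $w$. So there are holomorphic functions $g_j$, defined on balls exhausting $\C^n$, with
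$$
\log|g_j(w)|=q(w)+R_j^2\big[(u_j-p)(z_j+w/R_j)-(u_j-p)(z_j)\big].
$$
They satisfy $|g_j(0)|=1$ and $|g_j|\le e^q$. By \eqref{eq:bad}, $\log|g_j|\le-R_j^3+O(R_j^2)$ at the points of $\Lambda-w_j$ in any fixed compact set. Along a subsequence $w_j$ converges modulo $\Lambda$, and $g_j$ converges to an entire function $g\ne0$ with $|g|\le e^q$ that vanishes on a translate of $\Lambda$. Translating $g$ and multiplying it by the exponential of an affine function, we contradict (i). This proves the claim.

Let $c=\frac\pi2d^{1/n}$, and let $A$ be a positive Hermitian matrix with $\det A=1$. The claim and the inequality of arithmetic and geometric means give $\tr(AH_u)\ge nc$ in the viscosity sense. In suitable linear coordinates this operator is the Laplacian, so the inequality holds in the sense of distributions \cite[Section 3.2]{Ho2}. It therefore holds pointwise for $u_t=u*\chi_t$. Taking the infimum over $A$, we get $\M(H_{u_t})\ge d$.

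On the other hand, \eqref{eq:blowdown} shows that $\psi=\phi^\infty+2\e|z|^2$ satisfies $\nu_\psi\le d'\,dV$ for some $d'<d$. For small $t$ the open set
$$
\Omega=\{z\in B(0,1/2):u_t(z)+\e/8>\psi(z)\}
$$
contains $0$ and is relatively compact in $B(0,1/2)$. The comparison principle of Bedford and Taylor \cite{BT} gives $\nu_{u_t}(\Omega)\le\nu_\psi(\Omega)$. Thus $d|\Omega|\le d'|\Omega|$, a contradiction.

\smallskip
\noindent(b) Suppose that $D^+_\phi(\Lambda)<1$ and fix $d<d'<d/D^+_\phi(\Lambda)$. We first show that $\M(H_{\phi_r})\ge d'$ everywhere if $r$ is large. Otherwise this fails at points $b_j$ for some $r=R_j\to\infty$. Along a subsequence,
$$
H_{\phi_{R_j}}(b_j)=\int H_{\phi^j}\,\chi\,dV\longrightarrow\int H_{\phi^\infty}\,\chi\,dV .
$$
By \eqref{eq:blowdown} and the concavity of $\det^{1/n}$ on positive matrices, $\M$ exceeds $d'$ at the limit, which is a contradiction.

The Hermitian forms with $mI\le H_q\le MI$ and $\M(H_q)\ge d'$ form a compact set. Hence there are $\e>0$ and finitely many forms $q'>0$ with $\M(H_{q'})>d$ such that each of these $q$ dominates some $q'+\e|z|^2$. By (ii), for each such $q$ there is an entire function $g_q$ with
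$$
g_q(0)=1,\qquad g_q=0\ \text{ on }\Lambda\setminus\{0\},\qquad|g_q|\le Ce^{q-\e|z|^2},
$$
where $C$ is independent of $q$. In the notation of \eqref{eq:model}, put $F_\lambda(z)=\theta(z-\lambda)\,g_{q_\lambda}(z-\lambda)\,e^{h_\lambda(z)}$ for $\lambda\in\Lambda$. Then $F_\lambda(\mu)=\delta_{\lambda\mu}e^{\phi_r(\lambda)}$ for $\mu\in\Lambda$ and, uniformly for large $r$,
$$
|F_\lambda|e^{-\phi_r}\lesssim e^{-\e|z-\lambda|^2},\qquad|\db F_\lambda|e^{-\phi_r}\lesssim e^{-\e\varrho^2/8}e^{-\e|z-\lambda|^2/2}.
$$
Given $c\in\ell^2(\Lambda)$, let $\Phi=\sum c_\lambda F_\lambda$ and let $u$ be H\"ormander's solution of $\db u=\db\Phi$ for the weight $\phi_r$. Schur's test and \eqref{eq:submean} give
$$
\|\Phi-u\|_{\phi_r}\lesssim\|c\|_2,\qquad\sum_{\lambda\in\Lambda}|u(\lambda)|^2e^{-2\phi_r(\lambda)}\lesssim e^{-\e\varrho^2/4}\|c\|_2^2 .
$$
So for large $r$ the entire function $\Phi-u$ has normalized values within $\frac12\|c\|_2$ of $c$. By iteration, $\Lambda$ is interpolating for $F^2_{\phi_r}=F^2_\phi$.
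\end{proof}

\section{Small Perturbations of Separated Sequences}\label{sec:perturb}

A \emph{$\delta$-perturbation} of a separated sequence $\Lambda=\{a_j\}$ is a separated sequence $\{z_j\}$ with $|z_j-a_j|\le\delta$ for all $j$.

\begin{theorem}\label{thm:perturb}
Let $\phi$ be a weight and let $\Lambda\subset\C^n$ be separated. The following are equivalent:
\begin{enumerate}
\item $D^-_\phi(\Lambda)>1$.
\item For every $\delta>0$, some $\delta$-perturbation of $\Lambda$ is sampling for $F^2_\phi$.
\item For some $\delta>0$, some $\delta$-perturbation of $\Lambda$ is sampling for $F^2_\phi$.
\end{enumerate}
The same holds with $D^+_\phi(\Lambda)<1$ in {\rm(1)} and ``interpolating'' in {\rm(2)} and {\rm(3)}.
\end{theorem}

The implication $(2)\Rightarrow(3)$ is trivial, and $(3)\Rightarrow(1)$ follows from Theorem~\ref{thm:necessary}. To prove $(1)\Rightarrow(2)$ we fix $\delta<1$ smaller than a third of the separation of $\Lambda$. We take the $z_j$ to be independent random points, uniformly distributed in $\overline B(a_j,\delta)$.

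\subsection{Auxiliary results}

\begin{lemma}\label{lem:harnack}
Let $v\le0$ be psh on $B(a,3r)$, with $\max_{\overline B(a,r)}v\ge-A$, where $A>0$. Let $0<s\le r/2$ and $A'=A\log_2(2r/s)$. Then $\max_{\overline B(a,s)}v\ge-A'$, and
$$
|\{z\in B(a,s):v(z)<-t\}|\le C_ns^{2n}e^{-t/(2A')}\qquad(t>0).
$$
\end{lemma}

\begin{proof}
The first assertion follows from the convexity of $\max_{\overline B(a,s)}v$ in $\log s$. Let $b\in\overline B(a,s)$ satisfy $v(b)\ge-A'$. By \cite[Theorem 4.4.5]{Ho1}, a psh function $w<1$ in the unit ball with $w(0)=0$ satisfies $\int_{B(0,1/2)}e^{-w}dV\le C_n$. Apply this, after rescaling, to $(v-v(b))/(2A')$ on $B(b,4s)$, and use Chebyshev's inequality.
\end{proof}

Let $\mathcal Q_L$ be the standard partition of $\C^n$ into half-open cubes of side $L$. The next proposition is the main estimate of this section.

\begin{proposition}\label{prop:determinant}
Let $\psi$ be a weight and $0<\eta<1$. For all large $L$ there is $C=C(\psi,L,\delta)$ with the following property. Let $a_1,\dots,a_N$, $N\ge2$, be points such that each $Q\in\mathcal Q_L$ contains at most $(1-\eta)\nu_\psi(Q)$ of them, counted with multiplicity. If the $z_j$ are independent and uniform in $\overline B(a_j,\delta)$, then
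$$
\mathbb E\big[-\log\Gr_\psi(z_1,\dots,z_N)\big]\le CN\log N .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: a good configuration at bounded distance.} For $Q\in\mathcal Q_L$ let $Q'$ be the concentric cube of side $L-2\sqrt L$. By Proposition~\ref{prop:trace}, $\N_{1/2}(Q')\ge(1-\eta)\nu_\psi(Q)$ for large $L$. Let $Q_j$ be the cube containing $a_j$. We can assign to $a_j$ a unit eigenfunction $g_j$ of $T_{Q_j'}$ with eigenvalue $t_j>1/2$, so that functions assigned to the same cube are orthogonal. If $P$ is the orthogonal projection onto $F^2_\psi$, then $g_j=P\gamma_j$ with $\gamma_j=t_j^{-1}\mathbf 1_{Q_j'}g_j$.

For $c\in\C^N$ let $\Gamma_Q=\sum_{a_j\in Q}c_j\gamma_j$. Then $\sum_Q\|P\Gamma_Q\|_\psi^2=|c|^2$ and $\sum_Q\|\Gamma_Q\|_\psi^2\le2|c|^2$. The supports of different $\Gamma_Q$ are at distance at least $2\sqrt L$. So \eqref{eq:kernel} and Schur's test give, for large $L$,
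$$
\Big\|\sum c_jg_j\Big\|_\psi^2=|c|^2+\sum_{Q\ne\widetilde Q}\langle P\Gamma_Q,\Gamma_{\widetilde Q}\rangle_\psi\ge\tfrac12|c|^2 .
$$
Thus $\|g_1\wedge\dots\wedge g_N\|^2\ge2^{-N}$. On the other hand,
$$
g_j=\int_{Q_j'}\beta_j(w)\,k_w\,dV(w),\qquad\beta_j(w)=\gamma_j(w)\|K_w\|_\psi e^{-2\psi(w)},
$$
and $\int|\beta_j|\,dV\lesssim L^n$. By multilinearity there are $w_j\in Q_j$ with $\log\Gr_\psi(w_1,\dots,w_N)\ge-CN$.

\emph{Step 2: propagation.} Let $L'=\sqrt{2n}\,L$, and take $h_j$ from Lemma~\ref{lem:potential} for $\psi$ on $B(a_j,3L')$. By \eqref{eq:kernel}, for a suitable $C_1$ the psh function
$$
v(z_1,\dots,z_N)=\log\|K_{z_1}\wedge\dots\wedge K_{z_N}\|^2-2\sum_j\re h_j(z_j)-C_1N
$$
satisfies $v\le\log\Gr_\psi\le v+2C_1N$ on $\prod B(a_j,3L')$. In particular $v\le0$ and $v(w)\ge-CN$. Apply the first part of Lemma~\ref{lem:harnack}, in one variable, to $\zeta\mapsto v(a+\zeta(w-a))$ with $r=1$ and $s=\delta/(NL')$. We obtain a point $b=(b_j)$ with $|b_j-a_j|\le\delta/N$ and $v(b)\ge-CN\log N$.

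The product of the balls $B(b_j,(1+1/N)\delta)$ contains the product of the balls $B(a_j,\delta)$. The ratio of their volumes is $(1+1/N)^{2nN}\le e^{2n}$. Since $v\le0$, the sub-mean value inequality on the larger product gives $\mathbb E[-v]\le-e^{2n}v(b)$.
\end{proof}

Let $\mathcal A_R=\frac R{2n}\Z^{2n}$. Every point of $\C^n$ is at distance less than $R/2$ from $\mathcal A_R$.

\begin{lemma}\label{lem:lll}
There is $p_n>0$ with the following property. For each $a\in\mathcal A_R$, let $E_a$ be an open subset of $\prod_j\overline B(a_j,\delta)$ of probability at most $p_n$, determined by the $z_j$ with $a_j\in B(a,R)$. Then some configuration $\{z_j\}$ lies in none of the $E_a$.
\end{lemma}

\begin{proof}
The event $E_a$ is independent of the family of all $E_{a'}$ with $|a-a'|\ge2R$. This excludes at most $D=D(n)$ other events. If $e\,p_n(D+1)\le1$, the Lov\'asz local lemma \cite[Chapter 5]{AS} shows that any finitely many $E_a$ can be avoided simultaneously. The product space is compact, so all of them can.
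\end{proof}

The last lemma shows that a weak bound on one determinant rules out \eqref{eq:bad}.

\begin{lemma}\label{lem:count}
Let $\e>0$ and $\psi=\phi+2\e|z|^2$. There is $\eta\in(0,1)$ such that the following holds for all large $R$. Let $Z\subset B(a,R)$ be a finite set with
$$
\#Z\ge(1-\eta)\nu_\psi(B(a,R)),\qquad\log\Gr_\psi(Z)\ge-R^{2n+1/4},
$$
and let $b\in B(a,R/2)$. Then no entire function satisfies \eqref{eq:bad} with $Z$ in place of $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $f$ does. Removing points from $Z$ does not decrease $\Gr_\psi(Z)$, so we may assume $\#Z\lesssim R^{2n}$. We may also replace $\psi$ by $\phi+2\e|z-b|^2$. The difference is pluriharmonic, so $\nu_\psi$, $\Gr_\psi$ and the numbers $\N_t$ do not change. We construct two almost orthogonal subspaces of $F^2_\psi$ concentrated on $B'=B(a,R+R^{3/4})$.

\emph{Multiples of $f$.} Let $r=\kappa R$, with $\kappa\in(0,1/2)$ to be chosen, and let $\ell=\lfloor r^2\rfloor$. The space $\mathcal V$ of products $fp$, with $p$ a polynomial of degree at most $\ell$, has dimension at least $r^{2n}/n!$. Normalize $p$ by $\max_{\overline B(b,r)}|p|=|p(w)|=1$, where $w\in\overline B(b,r)$. Then $|p(z)|\le\max(1,|z-b|/r)^\ell$.

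The psh function $\log|p|-\ell\log3$ is nonpositive on $B(w,2r)\supset B(b,r)$. So the mean of $\log|p|$ over $B(b,r)$ is at least $-4^n\ell\log3$. The mean of $\log|f|-\psi$ over the same ball is at least $-Cr^2$, because $|f(b)|=e^{\psi(b)}$ and $\Delta\psi$ is bounded. Jensen's inequality yields
$$
\|fp\|_\psi\ge e^{-C_2r^2},\qquad C_2=C_2(n,M,\e).
$$
Fix $\kappa$ with $\kappa\le\e/4$ and $C_2\kappa^2\le\e/32$. If $s=|z-b|\ge R/2$, then $\ell\log(s/r)\le rs\le\e s^2/2$, and hence $|fp|e^{-\psi}\le e^{R-\e s^2/2}$. So the norm of $fp$ outside $B(b,R/2)\subset B'$ is $O(e^{R-\e R^2/16})$. On $Z$ we have $|fp|e^{-\psi}\le e^{-R^3+O(R^2)}$. Consequently, a unit vector $g\in\mathcal V$ has norm $o(1)$ outside $B'$ and satisfies $|\langle g,k_z\rangle_\psi|\le e^{-R^3/2}$ for $z\in Z$.

\emph{Combinations of kernels.} The Gram matrix of $\{k_z\}_{z\in Z}$ has trace $\#Z$ and determinant at least $\exp(-R^{2n+1/4})$. So only $O(R^{2n-1/4})$ of its eigenvalues are smaller than $e^{-\sqrt R}$. The remaining eigenvectors give a subspace $\mathcal U$ of dimension $\#Z-o(R^{2n})$, whose unit vectors have the form $\sum c_zk_z$ with $\sum|c_z|\le e^{\sqrt R}$. By \eqref{eq:kernel} these vectors have norm $o(1)$ outside $B'$. Their inner products with unit vectors of $\mathcal V$ are $o(1)$ as well.

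For large $R$ it follows that the sum $\mathcal U+\mathcal V$ is direct, and that $\langle T_{B'}g,g\rangle_\psi>\frac12\|g\|_\psi^2$ for every nonzero $g$ in it. By the min-max principle and Proposition~\ref{prop:trace},
$$
(1-\eta)\nu_\psi(B(a,R))+\frac{\kappa^{2n}}{n!}R^{2n}\le\nu_\psi(B(a,R))+o(R^{2n}).
$$
This is false for large $R$ if $\eta$ is small enough in terms of $\kappa$, $n$, $M$ and $\e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:perturb} for sampling}

Assume that $D^-_\phi(\Lambda)>1$. Choose $\e>0$ so that $D^-_\psi(\Lambda)>1$ for $\psi=\phi+2\e|z|^2$, and take $\eta$ from Lemma~\ref{lem:count}. Fix $L$ so large that Proposition~\ref{prop:determinant} holds with $\eta/2$, and that every $Q\in\mathcal Q_L$ contains a set of points of $\Lambda$ with cardinality between $(1-2\eta/3)\nu_\psi(Q)$ and $(1-\eta/2)\nu_\psi(Q)$. Select one such set in each cube.

For $a\in\mathcal A_R$, let $Z_a$ consist of the perturbations $z_j$ of the selected points in the cubes contained in $B(a,R-1)$. Then $Z_a\subset B(a,R)$, and $\#Z_a\ge(1-\eta)\nu_\psi(B(a,R))$ for large $R$. By Proposition~\ref{prop:determinant} and Markov's inequality, the open event
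$$
E_a=\{\log\Gr_\psi(Z_a)<-R^{2n+1/4}\}
$$
has probability $O(R^{-1/4}\log R)$, uniformly in $a$. For large $R$, Lemma~\ref{lem:lll} gives a $\delta$-perturbation that avoids all the $E_a$. By Lemma~\ref{lem:count}, no $f$ and $b$ satisfy \eqref{eq:bad} for this sequence. By Lemma~\ref{lem:local}, it is sampling. \qed

\subsection{Proof of Theorem~\ref{thm:perturb} for interpolation}

Assume that $D^+_\phi(\Lambda)<1$. Choose a small $\e\in(0,m)$ and put $\psi=\phi-\e|z|^2$. Choose also a sparse auxiliary lattice $\Gamma$, a number $\eta>0$ and a large $L$ such that
$$
\#(\Lambda\cap Q)+\#(\Gamma\cap Q)\le(1-\eta)\nu_\psi(Q)\qquad(Q\in\mathcal Q_L)
$$
and Proposition~\ref{prop:determinant} applies. We perturb the points of $\Gamma$ independently too. They will serve only to estimate probabilities. Let $r=R^{(2n+1)/(2n+2)}$, so that $r=o(R)$ and $r^{2n+2}=R^{2n+1}$.

Fix $a\in\mathcal A_R$. For $a_j\in\Lambda\cap B(a,R/2)$, let $Y_j\subset F^2_\psi$ be the span of the kernels $k_{z_i}$ with $a_i\in\Lambda\cap B(a,R)$ and $i\ne j$. Put $d_j(z)=\operatorname{dist}(k_z,Y_j)$, and let
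$$
E_a=\{\log d_j(z_j)<-rR\ \text{ for some }a_j\in\Lambda\cap B(a,R/2)\}.
$$
This event is open, because $d_j(z_j)$ is an infimum of continuous functions of the configuration. We show that its probability tends to $0$ as $R\to\infty$, uniformly in $a$.

Let $Z$ consist of the perturbations of all the points of $\Lambda$ and of $\Gamma$ in $B(a,R)$. By Proposition~\ref{prop:determinant}, $\log\Gr_\psi(Z)\ge-R^{2n+1}$ with probability $1-o(1)$. Suppose that this holds, and fix $j$. Listing the kernels that span $Y_j$ first, we see that $\Gr_\psi(Z)\le\prod d_j(w)^2$, where $w$ runs over the perturbed points of $\Gamma$ in $B(a_j,r)$. There are at least $cr^{2n}$ of them. Hence
\begin{equation}\label{eq:somewhere}
\max_{\overline B(a_j,r)}\log d_j\ge-C_3r^2 .
\end{equation}

The function $d_j$ does not depend on $z_j$. Condition on all the other points, and suppose that \eqref{eq:somewhere} holds. Let $P_j$ be the orthogonal projection onto $Y_j^\perp$, and take $h$ from Lemma~\ref{lem:potential} for $\psi$ on $B(a_j,3r)$. For a suitable $C$, the psh function $v(z)=\log\|P_jK_z\|_\psi-\re h(z)-Cr^2$ satisfies
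$$
v\le\log d_j\le v+2Cr^2,\qquad v\le0 .
$$
By Lemma~\ref{lem:harnack} with $s=\delta$, the conditional probability that $\log d_j(z_j)<-rR$ is at most $C\exp\big(-cR/(r\log R)\big)$. Since $R/r=R^{1/(2n+2)}$ and there are $O(R^{2n})$ indices $j$, we conclude that $\mathbb P(E_a)=o(1)$.

For large $R$, Lemma~\ref{lem:lll} gives a $\delta$-perturbation $\{z_j\}$ of $\Lambda$ that avoids all the $E_a$. Given $j$, choose $a\in\mathcal A_R$ with $a_j\in B(a,R/2)$. By \eqref{eq:kernel}, a multiple $g_j$ of $P_jK_{z_j}$ satisfies $g_j(z_j)=e^{\psi(z_j)}$ and $|g_j|\lesssim e^{\psi+rR}$. It vanishes at every $z_i\ne z_j$ with $|z_i-z_j|<R/3$. Put $f_j(z)=g_j(z)e^{2\e\langle z,z_j\rangle-\e|z_j|^2}$. Then
$$
f_j(z_j)=e^{\phi(z_j)},\qquad|f_j(z)|e^{-\phi(z)}\lesssim e^{rR-\e|z-z_j|^2}.
$$
By Schur's test, $c\mapsto\sum c_jf_j$ is bounded from $\ell^2$ to $F^2_\phi$. Moreover, the matrix $\big(f_j(z_i)e^{-\phi(z_i)}\big)$ differs from the identity by an operator of norm $O(e^{rR-\e R^2/18})$ on $\ell^2$. Since $rR=o(R^2)$, this matrix is invertible for large $R$. Therefore $\{z_j\}$ is interpolating for $F^2_\phi$. \qed

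\end{document}
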